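\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\mathrm{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\renewcommand{\L}{\mathcal L}
\renewcommand{\O}{\mathcal O}
\renewcommand{\d}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\hh}{\hat h}
\newcommand{\he}{\mathring h}
\newcommand{\tg}{\tilde g}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
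\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The sharp range of stability for Ricci-flat ALE manifolds]{The sharp range of stability of Ricci-flat ALE manifolds under Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that linearly stable and integrable Ricci-flat ALE manifolds are stable under Ricci flow with respect to perturbations in $L^p\cap L^\infty$ for every $p\in(1,\infty)$. This was known for $p<n$. The flow converges without reparametrization, at the rate $o(t^{-n/2p})$. For $p=\infty$, both stability and convergence fail on every non-flat such manifold. The hypotheses hold whenever there is a parallel spinor.

The proof glues the ALE metric to a Ricci flow on its asymptotic cone. As an application, we obtain positive scalar curvature rigidity at the critical exponent $p=\frac n{n-2}$.
\end{abstract}

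\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow on a manifold $M^n$ is a family of Riemannian metrics which evolves by
\[
\d_tg_t=-2\Ric_{g_t}.
\]
Ricci-flat metrics are its stationary points, and one would like to know which perturbations of such a metric the flow removes. For asymptotically locally Euclidean (ALE) metrics this question is tied to the formation of singularities, since they occur as blowup limits \cite{App19}.

This paper determines how slowly a perturbation of a linearly stable and integrable Ricci-flat ALE metric may decay. A fall-off of order $(\log r)^{-1-\e}$ is enough for stability and convergence. A fall-off of order $(\log r)^{-1}$ is enough for neither.

Euclidean space was treated by Schn\"urer, Schulze and Simon \cite{SSS08}, Koch and Lamm \cite{KL12} and Appleton \cite{App18}. For ALE manifolds, Deruelle and Kr\"oncke \cite{DK17} proved stability in $L^2\cap L^\infty$. Kr\"oncke and Petersen \cite{KP20} reached $L^p\cap L^\infty$ for $p<n$, assuming integrability and a parallel spinor, and showed that the Ricci flow itself converges if $p<\frac{3n}4$. Stolarski and Waldron \cite{SW26} recently gave a simpler proof, which replaces the spinor by linear stability and a decay condition and gives local convergence of the Ricci flow for all $p<n$. They also treat weighted H\"older spaces. Deruelle and Ozuch \cite{DO21} use a {\L}ojasiewicz inequality in weighted H\"older spaces instead of integrability. All these results on non-flat ALE manifolds require, in a pointwise or integral sense, a fall-off faster than $r^{-1}$.

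\subsection{Geometric setup}

\begin{definition}
A complete manifold $(M^n,\hh)$ is \emph{ALE of order $\tau>0$} if the complement of a compact set is identified with $(\R^n\setminus B)/\Gamma$, where $B$ is a ball and $\Gamma\subset \mathrm{SO}(n)$ is a finite group acting freely on $\R^n\setminus\{0\}$, in such a way that $|\d^j(\hh-\he)|\le C_jr^{-\tau-j}$ for all $j$. Here $\he$ is the Euclidean metric and $r=|x|$.
\end{definition}

Throughout, $(M,\hh)$ is a Ricci-flat ALE manifold which is \emph{not flat}. Then $n\ge4$, and $\Gamma$ is nontrivial by the Bishop--Gromov theorem, so $\Gamma$ fixes no nonzero vector. By a theorem of Kr\"oncke and Szab\'o \cite{KS22}, we may choose coordinates of order $n$. We fix a smooth function $\rho\ge1$ which equals $r$ outside a compact set. Norms, covariant derivatives and the $L^2$-product $(\cdot,\cdot)$ refer to $\hh$ unless we say otherwise.

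For metrics $g$ and $b$, the de Turck vector field and the Ricci-de Turck operator are
\[
V(g,b)^l=g^{ij}\big(\Gamma(g)^l_{ij}-\Gamma(b)^l_{ij}\big),\qquad \D(g,b)=-2\Ric_g+\L_{V(g,b)}g .
\]
The linearization of $\D(\cdot,\hh)$ at $\hh$ is $-\Delta_L$, where $\Delta_L=\n^*\n-2\Rm$ is the Lichnerowicz Laplacian. Let $\K$ be its $L^2$-kernel. Let $\F$ be the set of metrics $h$ in a small $L^2\cap L^\infty$-neighbourhood of $\hh$ with $\Ric_h=0$ and $V(h,\hh)=0$.

\begin{definition}
The metric $\hh$ is \emph{linearly stable} if $\Delta_L\ge0$ on $L^2$. It is \emph{integrable} if, near $\hh$, the set $\F$ is a manifold with $T_{\hh}\F=\K$.
\end{definition}

Initial metrics are smooth and $L^\infty$-close to $\hh$, but need not have bounded curvature. As in \cite{KP20}, the Ricci flow starting at such a metric is the one obtained from the flow $\d_tg=\D(g,\hh)$ for $t\le1$. It has bounded curvature for $t>0$, so its continuation is unique \cite{CZ06}.

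\subsection{Main results}

We measure perturbations in the norm
\[
\norm u_*:=\norm u_{L^\infty}+\int_M|u|\,\rho^{-n}\,dV .
\]
By H\"older's inequality, $\norm u_*\le C_p\norm u_{L^p\cap L^\infty}$ for every $p<\infty$.

\begin{thm}\label{thm:main}
Let $\hh$ be linearly stable and integrable. There are $\delta_0,C>0$ such that the following holds whenever $\norm{g_0-\hh}_*\le\delta_0$. The Ricci flow $g_t$ starting at $g_0$ exists for all time and converges in $C^\infty_\loc$ to a metric $g_\infty$ which is isometric to some $h_\infty\in\F$. There are diffeomorphisms $\phi_t$ such that $\phi_t^*g_t\to h_\infty$ in $C^\infty_\loc$ and
\[
\norm{\phi_t^*g_t-\hh}_*\le C\norm{g_0-\hh}_*\qquad\text{for all }t\ge0.
\]
If in addition $g_0-\hh\in L^p$ for some $p\in(1,\infty)$, then:
\begin{itemize}
\item[(i)] $\phi_t^*g_t\to h_\infty$ in $L^p\cap L^\infty$. If $\norm{g_0-\hh}_{L^p\cap L^\infty}$ is small enough, depending on $p$, then
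\[
\norm{\phi_t^*g_t-\hh}_{L^p\cap L^\infty}\le C_p\norm{g_0-\hh}_{L^p\cap L^\infty}\qquad\text{for all }t\ge0.
\]
\item[(ii)] For every $j\ge0$, as $t\to\infty$,
\[
\norm{\Ric_{g_t}}_{C^j(g_t)}=o\big(t^{-1-\frac n{2p}}\big),\qquad \norm{g_t-g_\infty}_{C^j(g_\infty)}=o\big(t^{-\frac n{2p}}\big).
\]
\end{itemize}
\end{thm}

For comparison, the estimates of \cite{KP20} give $\norm{g_t-g_\infty}_{C^j}=O(t^{\frac12-\frac n{2p}+\e})$ for $p<\frac{2n}3$. The exponents in (ii) are optimal at least for $p>\frac n{n-2}$, see Remark \ref{rem:rate}.

The theorem does not extend to $p=\infty$, whatever diffeomorphisms one allows. Let
\[
d_L(g,g'):=\inf\{\lambda\ge0\mid e^{-\lambda}g'\le\phi^*g\le e^\lambda g'\text{ for some diffeomorphism }\phi\}.
\]

\begin{thm}\label{thm:infty}
Let $\hh$ be linearly stable and integrable. There are $\e_0,c,C>0$ such that the following holds for all small $\delta>0$.
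\begin{itemize}
\item[(i)] There is a metric $g_0$ with $|g_0-\hh|\le C\delta/\log(2+\rho)$ whose Ricci flow exists for all time and satisfies
\[
\liminf_{t\to\infty}d_L(g_t,\hh)\le C\delta<\e_0\le\limsup_{t\to\infty}d_L(g_t,\hh).
\]
In particular, it has no limit modulo diffeomorphisms.
\item[(ii)] If $\norm{g_0-\hh}_{L^\infty}\le\delta$, the flow exists for $t\le e^{c/\delta}$, and $d_L(g_t,\hh)\le C\delta\log(2+t)$ for these $t$. There is a metric $g_0$, equal to $\hh$ outside a compact set, with $\norm{g_0-\hh}_{L^\infty}\le C\delta$ and $d_L(g_t,\hh)\ge\e_0$ for all $t\ge e^{C/\delta}$.
\end{itemize}
\end{thm}

The next result removes the integrability assumption from \cite{KP20}. Thus our theorems apply to every non-flat ALE manifold with a parallel spinor, in particular to all ALE gravitational instantons.

\begin{thm}\label{thm:spinor}
If $(M,\hh)$ carries a parallel spinor, it is linearly stable and integrable.
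\end{thm}

Linear stability is due to \cite{Wan91,DWW05}, and integrability in the K\"ahler case to \cite{DK17}. The case of holonomy $\mathrm{Spin}(7)$ is left open in \cite{KP20,SW26}. We settle it by adapting the deformation theory of the compact case \cite{Joy00}. Lehmann's work \cite{Leh21} on asymptotically conical $\mathrm{Spin}(7)$-manifolds in the non-$L^2$ range is closely related.

\begin{thm}\label{thm:psc}
Let $\hh$ be linearly stable and integrable. Every metric $g$ with
\[
\norm{g-\hh}_*\le\delta_0,\qquad \scal_g\ge0,\qquad g-\hh\in L^{\frac n{n-2}}
\]
is Ricci-flat.
\end{thm}

Kr\"oncke and Petersen \cite{KP20} proved such a statement for $L^p$ with $p<\frac n{n-2}$, gave counterexamples for $p>\frac n{n-2}$, and left the endpoint open. For related results on $\R^n$, see \cite{App18,CLW26}.

We do not treat non-integrable metrics, and we make no claim about general bounded perturbations after time $e^{c/\delta}$.

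\subsection{Outline of the proof of stability}

In \cite{KP20} the flow is written as $h_t+k_t$ with $h_t\in\F$, and $|\d_th_t|$ is bounded by $|k_t|^2\approx t^{-n/p}$. This is integrable only for $p<n$. However, in the region $r\ll\sqrt t$ the terms of $k_t$ which are constant or linear in $x$ can be removed by a change of coordinates. The first geometric term is a curvature, of size $t^{-1-n/2p}$, and this is integrable for all finite $p$.

To use this, we let the perturbation evolve on the cone $\R^n/\Gamma$ and choose coordinates in which the resulting metric $\he+\gamma_t$ is Euclidean to first order at the tip. We then write the flow on $M$ as
\[
h_{a(t)}+\gamma_t+k_t,\qquad h_{a(t)}\in\F .
\]
The source term in the equation for $k$ is a product of the cone curvature with the $r^{-n}$ tail of the ALE metric. A barrier and a Liouville theorem show that $k$ and $\dot a$ are no larger than this curvature.

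The role of the curvature at an orbifold point was discovered by Biquard \cite{Biq13} for Einstein metrics. Brendle and Kapouleas \cite{BK17} and Deruelle and Ozuch \cite{DO24} constructed Ricci flows by gluing ALE metrics of varying size to orbifolds. We take from these works the idea of gluing and modulating, and the use of a Liouville theorem for weighted estimates. Here the orbifold flow is built from arbitrary initial data.

\subsection{Structure of the paper}

Section \ref{sec:F} describes $\F$ and proves Theorem \ref{thm:spinor}. Section \ref{sec:cone} constructs the flow on the cone. Section \ref{sec:apriori} contains the main estimate. Theorems \ref{thm:main} and \ref{thm:psc} are proved in Section \ref{sec:long}, and Theorem \ref{thm:infty} in Section \ref{sec:infty}.

\section{The space of gauged Ricci-flat metrics}\label{sec:F}

We write $T=\O(\rho^{-\tau})$ if $|\n^jT|\le C_j\rho^{-\tau-j}$ for all $j$, and $C^{j,\alpha}_{-\tau}$ for the corresponding weighted H\"older spaces. We use the following standard facts \cite{LM85,Bar86}, which come with estimates.
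\begin{itemize}
\item For $0<\tau<n-2$, the operators $\n^*\n$, $\Delta_L$ and the Hodge Laplacian are Fredholm of index zero from $C^{j+2,\alpha}_{-\tau}$ to $C^{j,\alpha}_{-\tau-2}$. Their kernels do not depend on $j,\tau$, their images are the $L^2$-annihilators of their kernels, and $\n^*\n$ is invertible.
\item Let $\mathring\Delta=-\sum\d_i^2$. If $v\to0$ at infinity and $\mathring\Delta v=\O(r^{-\tau-2})$ with $\tau>0$ not an integer, then $v$ is, up to $\O(r^{-\tau})$, a finite sum of homogeneous harmonic functions of degrees $2-n,1-n,\dots$
\end{itemize}

\subsection{Asymptotic structure}

The next lemma continues an argument from \cite{DK17}. For elements of $\K$, in the presence of a parallel spinor, its conclusion is in \cite{KP22}.

\begin{lem}\label{lem:decay}
Let $v$ be a symmetric $2$-tensor on the end with $v=\O(r^{-\tau})$ for all $\tau<n-2$, and let $\bar v=v-\frac12(\tr_{\he}v)\he$. Suppose that
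\[
\mathring\Delta v=\sum_{j\le2}c_j\d^jv,\qquad \div_{\he}\bar v=\sum_{j\le1}c'_j\d^jv,
\]
where $c_j=\O(r^{j-7/2})$ and $c'_j=\O(r^{j-5/2})$. Then $v=\O(r^{-n})$.
\end{lem}

\begin{proof}
Starting from $\tau=n-\frac94$, the first equation gives $\bar v=Ar^{2-n}+\O(r^{1-n})$ with a constant matrix $A$. The second gives $Ax=0$ for all $x$, so $v=\O(r^{1-n})$. The first equation now gives $\bar v_{ij}=b_{ijl}\d_lr^{2-n}+\O(r^{-n})$, where $b$ is constant, $\Gamma$-invariant and symmetric in $i,j$. By the second equation, $b_{ijl}\d_i\d_lr^{2-n}=0$. Hence $b_{ijl}+b_{lji}=c_j\delta_{il}$ for some vector $c$. This vector is $\Gamma$-invariant, so it vanishes. A $3$-tensor which is symmetric in one pair of indices and antisymmetric in another is zero.
\end{proof}

Let $h$ be Ricci-flat with $h-\he=\O(r^{-3/2})$, and let $e\in C^{2,\alpha}_{-\tau}$, $\tau>0$, solve $\Delta_{L,h}e=0$. The trace and the divergence of $e$ are harmonic and decay, so they vanish. By the lemma, $e=\O(\rho^{-n})$. In particular, $\K$ is the kernel of $\Delta_L$ on $C^{2,\alpha}_{-\tau}$. The linearized Ricci tensor is given by
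\[
2\Ric'_h(y)=\Delta_{L,h}y+\L_{\div y-\frac12d\,\tr y}\,h .
\]
Integration by parts therefore gives
\begin{equation}\label{eq:orth}
(\L_Xh,e)_{L^2(h)}=0,\qquad(\Ric'_h(y),e)_{L^2(h)}=0,
\end{equation}
provided that $X$, $y$ and $\n y$ are bounded and the integrals converge.

Choose a basis $e_1,\dots,e_N$ of $\K$ and smooth compactly supported tensors $\zeta_i$ with $(e_i,\zeta_j)=\delta_{ij}$. The map
\[
(u,\lambda)\mapsto\Big(\D(\hh+u,\hh)+\lambda^i\zeta_i,\ \big((u,\zeta_i)\big)_i\Big)
\]
from $C^{2,\alpha}_{-3/2}\times\R^N$ to $C^{0,\alpha}_{-7/2}\times\R^N$ has invertible differential at zero. For small $a\in\R^N$, let $(h_a-\hh,\lambda(a))$ be the preimage of $(0,a)$. By elliptic regularity, $h_a-\hh$ depends smoothly on $a$ in each $C^{j,\alpha}_{-\tau}$ with $\tau<n-2$. We write $\d_ih_a$ for its derivative with respect to $a_i$. At $a=0$ this is $e_i$.

\begin{prop}\label{prop:family}
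The metric $\hh$ is integrable if and only if $\lambda(a)=0$ for all small $a$. In this case $h_a\in\F$ and, uniformly for small $a$,
\begin{equation}\label{eq:ha}
(h_a-\hh,\zeta_i)=a_i,\qquad \d_ih_a=\O(\rho^{-n}),\qquad h_a-\he=\O(r^{-n}).
\end{equation}
\end{prop}

\begin{proof}
If $h\in\F$, interior estimates at scale $\rho$ give $|\n^j(h-\hh)|\le C_j\rho^{-n/2-j}\norm{h-\hh}_{L^2}$. So $h=h_a$ for some $a$ with $\lambda(a)=0$. If $\hh$ is integrable, these $a$ fill a neighbourhood of zero.

Conversely, let $\lambda\equiv0$. Then $\D(h_a,\hh)=0$, and the vector field $V=V(h_a,\hh)$ decays. By the Bianchi identity and the maximum principle for $|V|^2$, we get $V=0$ and $\Ric_{h_a}=0$, see \cite{DK17}. Differentiating the equations $\D(h_a,\hh)=0$ and $V(h_a,\hh)=0$ in $a$, we see that Lemma \ref{lem:decay} applies to $\d_ih_a$. This gives \eqref{eq:ha}, and the $h_a$ parametrize $\F$ near $\hh$.
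\end{proof}

\subsection{Integrability in the presence of a parallel spinor}

\begin{proof}[Proof of Theorem \ref{thm:spinor}]
We only have to prove integrability. The fundamental group of $M$ is finite, and the universal cover is again ALE. On the cover, choose the span of the $\zeta_i$ invariant under deck transformations. The construction of $h_a$ is then equivariant, so the $h_a$ with invariant parameter descend to $M$. We may therefore assume that $M$ is simply connected. The holonomy is then $\mathrm{SU}(n/2)$, $\mathrm{Sp}(n/4)$ or $\mathrm{Spin}(7)$, see \cite[Section 1.1]{KP20}. In the first two cases $M$ is K\"ahler, and hence integrable by \cite{DK17}.

So let $n=8$ and let $\Phi$ be the parallel Cayley form. For a trace-free symmetric tensor $s$, let $\Phi(s)$ be the pullback of $\Phi$ by the bundle map $\exp(s/2)$. This is a $\mathrm{Spin}(7)$-structure with metric $\hh+s+O(|s|^2)$, and
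\[
\Phi(s)=\Phi+\iota s+Q(s),\qquad Q(s)=O(|s|^2).
\]
Here $\iota$ is a parallel isomorphism onto the anti-self-dual $4$-forms, which intertwines $\Delta_L$ and the Hodge Laplacian $\Delta_H$. If $\Phi(s)$ is closed, its metric is Ricci-flat. For these facts, see \cite[Chapter 10]{Joy00}.

Decaying harmonic $4$-forms are $\O(\rho^{-\tau})$ for all $\tau<6$, so they are closed and coclosed. Let $\Pi$ be the $L^2$-projection onto them. For a $4$-form $\eta\in C^{3,\alpha}_{-5}$, solve $\Delta_H\beta=\eta-\Pi\eta$ with $\beta\in C^{5,\alpha}_{-3}$, using a bounded right inverse, and put $T\eta=(1-*)d^*d\beta$. Then $T$ is bounded on $C^{3,\alpha}_{-5}$ and takes values in the anti-self-dual forms. Since $*d^*d\beta$ is exact, $dT\eta=d\eta$.

For small $e\in\K$, the implicit function theorem gives a solution $s=e+O(|e|^2)$ in $C^{3,\alpha}_{-5}$ of
\[
\iota s+TQ(s)=\iota e.
\]
The form $\iota e$ is harmonic, so $d\Phi(s)=d(\iota s+TQ(s))=0$. We obtain Ricci-flat metrics $h=\hh+e+O(|e|^2)$.

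To fix the gauge, we look for $Y\in C^{4,\alpha}_{-4}$ such that $\exp Y\colon(M,h)\to(M,\hh)$ is harmonic. The linearization in $Y$ is the invertible operator $-\n^*\n$, so $Y$ exists. It is $O(|e|^2)$ because $e$ is trace-free and divergence-free. The pushforward $h'$ of $h$ is Ricci-flat, satisfies $V(h',\hh)=0$, and equals $\hh+e+O(|e|^2)$ in $C^{2,\alpha}_{-5}$. Thus $h'=h_a$ with $\lambda(a)=0$, where $a_i=(e,\zeta_i)+O(|e|^2)$ depends continuously on $e$. By a degree argument, these $a$ cover a neighbourhood of zero.
\end{proof}

From now on, $\hh$ is linearly stable and integrable. We fix $R_0$ so large that the $\zeta_i$ are supported in $\{\rho<R_0\}$, and that $\rho=r$ and $h_a-\he$ is small on $\{\rho\ge R_0\}$. We fix a cutoff $\chi=\chi(\rho)$ with $\chi=0$ for $\rho\le R_0$ and $\chi=1$ for $\rho\ge2R_0$. We also fix a cutoff $\theta\ge0$ with $\theta=1$ on $[0,\frac12]$ and $\theta=0$ on $[1,\infty)$.

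\section{Short-time estimates and the flow on the cone}\label{sec:cone}

\subsection{Short-time estimates for the Ricci-de Turck flow}

In this subsection the background $h$ is $\he$ on $\R^n$ or $h_a$ on $M$, and all quantities refer to $h$. By \cite{Shi89}, the equation $\d_tg=\D(g,h)$ for $g=h+u$ has the form
\begin{equation}\label{eq:rdt}
\d_tu-g^{ij}\n^2_{ij}u=\Rm*u+\n u*\n u,
\end{equation}
where the contractions $*$ have coefficients depending smoothly on $u$. If $u_0$ is smooth and $\norm{u_0}_{L^\infty}$ is small, there is a solution on $[0,1]$, and on $[0,\infty)$ in the Euclidean case. It is smooth up to $t=0$ and satisfies $t^{j/2}|\n^ju_t|\le C_j\norm{u_0}_{L^\infty}$, see \cite{Sim02,KL12}. We also use the usual local estimate up to the initial time,
\begin{equation}\label{eq:local}
\norm{u_t}_{C^j(B_{1/2})}\le C_j\Big(\sup_{B_1\times[0,t]}|u|+\norm{u_0}_{C^{j+2}(B_1)}\Big),\qquad t\le1,
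\end{equation}
for solutions with small initial data in $C^2$. Here $C_j$ depends on an upper bound for the right hand side.

\begin{lem}\label{lem:L1}
If $\norm{u_0}_{L^\infty}$ is small enough, then on the above time intervals
\[
t^{j/2}|\n^ju_t|(x)\le C_j\,t^{-n/2}\int e^{-2d(x,y)/\sqrt t}\,|u_0|(y)\,dV(y).
\]
\end{lem}

\begin{proof}
The metrics $t^{-1}h$ have uniformly bounded geometry, so we may assume $t=1$. Let $\mathcal H=\d_t-g^{ij}\n^2_{ij}$. By \eqref{eq:rdt}, convexity and the smallness of $u$,
\[
\mathcal H\sqrt{|u|^2+\e^2}\le C(|u|+|\n u|^2),\qquad \mathcal H|u|^2\le C|u|^2-|\n u|^2 .
\]
Let $\eta=\sqrt{|u|^2+\e^2}+A|u|^2$. If $2A|u|\le1$, then $|\n\eta|\le2|\n u|$ and $\mathcal H\eta\le C_A\eta-(A-C)|\n u|^2$. Choose a function $\varphi$ comparable to $e^{-2d(x,\cdot)}$ with $|\n\varphi|+|\n^2\varphi|\le C\varphi$. Integration by parts gives
\[
\int\varphi\,g^{ij}\n^2_{ij}\eta=\int\eta\,\tr\n^2\varphi-\int\n_i\big(\varphi(g^{ij}-h^{ij})\big)\n_j\eta\le C\int\varphi\,(\eta+|\n u|^2),
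\]
with $C$ independent of $A$. Fix $A$ large. Then $\frac d{dt}\int\varphi\eta\le C\int\varphi\eta$. Letting $\e\to0$, we get $\int\varphi|u_t|\le C\int\varphi|u_0|$ for $t\le1$. For $t\in[\frac12,1]$, we regard \eqref{eq:rdt} as a linear system whose coefficients have bounded derivatives. Interior estimates bound $|\n^ju_1|(x)$ by the $L^1$-norm of $u$ on $B_1(x)\times[\frac12,1]$.
\end{proof}

\subsection{The flow on the cone}\label{subsec:cone}

Our construction starts at time $1$, from a metric $\tg_1=h_{a_0}+u_1$ and a function $U\ge0$ on $M$ such that
\begin{equation}\label{eq:adm}
|\n^ju_1|\le A_jU\ \text{ for all }j,\qquad U(x)\le A_0U(y)\ \text{ if }d(x,y)\le2.
\end{equation}
The constants $A_j$ are fixed, and all other constants may depend on them. We put $\delta=\sup U$ and assume that $\delta$ is small.

If $g_0=h_{a_0}+u_0$ is only $L^\infty$-close to $h_{a_0}$, we first run the flow $\d_t\tg=\D(\tg,h_{a_0})$ up to time $1$. By Lemma \ref{lem:L1}, condition \eqref{eq:adm} then holds with
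\begin{equation}\label{eq:U}
U(x)=\int_Me^{-d(x,y)}|u_0|(y)\,dV(y),
\end{equation}
and we have $\norm U_*\le C\norm{u_0}_*$ and $\norm U_{L^p}\le C\norm{u_0}_{L^p}$ for $1\le p\le\infty$.

We identify tensors on the end with $\Gamma$-invariant tensors on $\{|x|\ge R_0\}\subset\R^n$. For $t\ge1$, define
\begin{align*}
m_t(x)&=t^{-n/2}\int_{|y|\ge R_0}e^{-|x-y|/\sqrt t}\,U(y)\,dy,\\
\omega(t)&=t^{-3/2}\Big(\delta+\int_MU\rho^{-n}\min\{\rho,t/\rho\}\,dV\Big).
\end{align*}
Then $m_t(x)\le e^{|x-x'|/\sqrt t}m_t(x')$ and $m_t\le C\delta$. The function $\omega$ is nonincreasing and $t^{3/2}\omega$ is nondecreasing. With $\xi=\rho/\sqrt t$, the weight in $t\omega(t)$ is $\rho^{-n}\min\{\xi,\xi^{-1}\}$. This dominates $ct^{-n/2}e^{-\xi}$, and $\int_0^\infty\min\{\xi,\xi^{-1}\}\frac{dt}t=4$. Hence
\begin{equation}\label{eq:omega}
m_t\le Ct\,\omega(t)\ \text{ on }\{|x|\le\sqrt t\},\qquad\omega(t)\le\frac{C\delta}t,\qquad\int_1^\infty\omega\,dt\le C\norm U_* .
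\end{equation}

Let $\bar g_t=\he+v_t$, $t\ge1$, solve $\d_t\bar g=\D(\bar g,\he)$ on $\R^n$ with $v_1=\chi u_1$. By uniqueness it is $\Gamma$-invariant. We have
\begin{equation}\label{eq:v}
|\d^jv_t|\le C_jt^{-j/2}m_t .
\end{equation}
For $t\ge2$ this is Lemma \ref{lem:L1}. For $t\le2$, we have $|\d^jv_1|\le C_jm_1$ by \eqref{eq:adm}, hence $|v_t|\le Cm_1$ by Lemma \ref{lem:L1}, and \eqref{eq:local} gives the derivatives.

We now normalize the $1$-jet at the origin. Let $A_t=\bar g_t(0)^{-1/2}$, let $\Gamma_t$ be the Christoffel symbols of $\bar g_t$ at $0$, and put
\[
\psi_t(x)=x+\theta(|x|/\sqrt t)\Big(A_tx-x-\tfrac12\Gamma_t(A_tx,A_tx)\Big).
\]
This map is $\Gamma$-equivariant, and $\psi_1=\mathrm{id}$. By \eqref{eq:v} and the flow equation,
\[
|\d^j(\psi_t-\mathrm{id})|+t\,|\d^j\d_t\psi_t|\le C_jt^{(1-j)/2}m_t(0).
\]
So $\psi_t$ is a diffeomorphism. The tensor $\bar\gamma_t=\psi_t^*\bar g_t-\he$ satisfies
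\begin{equation}\label{eq:cone}
\d_t\bar\gamma=-2\Ric_{\he+\bar\gamma}+\L_{\bar Z}(\he+\bar\gamma),\qquad \bar Z=\psi_t^*V(\bar g_t,\he)+(D\psi_t)^{-1}\d_t\psi_t .
\end{equation}
By construction, $\bar\gamma$ and $\d\bar\gamma$ vanish at the origin for all $t$. Moreover $\bar Z(0)=0$, since $\Gamma$ fixes no nonzero vector. Let $\ell=\min\{|x|,\sqrt t\}$. Combining \eqref{eq:v} with Taylor's theorem on $\{|x|\le\sqrt t\}$, we obtain
\begin{equation}\label{eq:gamma}
|\d^j\bar\gamma|+t\,|\d^j\d_t\bar\gamma|+\ell\,|\d^j\bar Z|\le C_j\,\frac{m_t}t\,\ell^{2-j}.
\end{equation}
On $M$ we put $\gamma=\chi\bar\gamma$, $Z=\chi\bar Z$ and $\ell=\min\{\rho,\sqrt t\}$, and we set $m_t=0$ on $\{\rho<R_0\}$. Then $\gamma$ and $Z$ satisfy \eqref{eq:gamma} as well.

\section{The Ricci-de Turck flow with a glued reference metric}\label{sec:apriori}

\subsection{The evolution equation}

For $t\ge1$ we solve
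\begin{equation}\label{eq:flow}
\d_t\tg=\D(\tg,\hh+\gamma)+\L_Z\tg
\end{equation}
with initial metric $\tg_1$. This system is strictly parabolic. It has a short-time solution with bounded derivatives, which continues as long as $\tg$ stays close to $\hh$ and its derivatives stay bounded. It is a Ricci flow up to the diffeomorphisms generated by
\[
X_t=V(\tg,\hh+\gamma)+Z.
\]
We define
\[
a_i(t)=(\tg_t-\hh,\zeta_i),\qquad k_t=\tg_t-h_{a(t)}-\gamma_t .
\]
Then $(k_t,\zeta_i)=0$ and $|a(1)-a_0|\le C\delta$. Since $k_1=(1-\chi^2)u_1+h_{a_0}-h_{a(1)}$, we have $|\n^jk_1|\le C_j\delta\rho^{-n}$.

Write $V(g,b)=V(g,\hh)-g^{ij}(\Gamma(b)-\Gamma(\hh))_{ij}$ and use \eqref{eq:rdt}. Subtracting the right hand side of \eqref{eq:flow} at $h_a+\gamma$ from its value at $\tg$, we get
\begin{equation}\label{eq:k}
\d_tk=\tg^{ij}\n^2_{ij}k+2\Rm(k)+H_1*\n k+H_2*k+S,\qquad S=E-\dot a^i\d_ih_a,
\end{equation}
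where
\[
E=\D(h_a+\gamma,\hh+\gamma)+\L_Z(h_a+\gamma)-\d_t\gamma .
\]
The tensors $H_1,H_2$ are smooth functions of $k$, $\n k$ and of tensors whose spatial derivatives are all bounded. With $z=h_a-\hh$, they satisfy
\begin{gather*}
|H_1|\le C(|\n z|+|\n\gamma|+|\n k|+|Z|),\\
|H_2|\le C\big(|\n^2z|+|\n^2\gamma|+|\n Z|+(|\n z|+|\n\gamma|+|\n k|)^2+|\Rm|(|z|+|\gamma|+|k|)\big).
\end{gather*}
By \eqref{eq:ha} and \eqref{eq:gamma}, as long as the right hand side below is small,
\begin{equation}\label{eq:coeff}
|\tg-\hh|+\ell|H_1|+\ell^2|H_2|\le C\big(|a|\rho^{-n}+m_t+\sqrt t\,\norm k_{C^1}\big).
\end{equation}

\begin{lem}\label{lem:error}
As long as $|a|$ and $\sqrt t\,\norm k_{C^1}$ are small, we have
\[
|\n^jE|\le C_j\frac{m_t}t\rho^{-n},\qquad|\dot a|\le C\norm k_{C^1(\{\rho\le R_0\})}.
\]
\end{lem}

\begin{proof}
On $\{\rho\le2R_0\}$, the first estimate follows from $\D(h_a,\hh)=0$ and \eqref{eq:gamma}. On $\{r\ge2R_0\}$, let $p=(p_1,p_2)=(h_a-\he,\hh-\he)$ and
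\[
\mathcal N(p,\gamma)=\D(\he+p_1+\gamma,\he+p_2+\gamma).
\]
Then $\mathcal N(p,0)=\mathcal N(0,0)=0$ and $\mathcal N(0,\gamma)=-2\Ric_{\he+\gamma}$. By \eqref{eq:cone},
\[
E=\int_0^1\!\!\int_0^1\d_s\d_{s'}\mathcal N(sp,s'\gamma)\,ds\,ds'+\L_Zp_1 .
\]
Each term in the integrand contains a factor from $p$ and a factor from $\gamma$, and two derivatives in total. We have $|\d^jp|\le C_j\rho^{-n}\ell^{-j}$. So by \eqref{eq:gamma}, each term is at most $C\rho^{-n}\cdot m_tt^{-1}\ell^2\cdot\ell^{-2}$. The same bound holds for $\L_Zp_1$, and for derivatives since $\ell\ge1$.

For the second estimate, pair \eqref{eq:k} with $\zeta_i$. We have $(\d_tk,\zeta_i)=(E,\zeta_i)=0$ and $(\d_jh_a,\zeta_i)=\delta_{ij}$. It remains to integrate the second order term by parts once.
\end{proof}

\subsection{A barrier}

For $0<\mu<n-2$ and $\beta>0$ with $2\beta+\mu<n$, let
\[
w_{\beta,\mu}=t^{-\beta}\rho^{-\mu}(1+\rho/\sqrt t)^{\mu-n}.
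\]

\begin{lem}\label{lem:barrier}
There are $R\ge2R_0$ and $\e',C>0$, depending on $\beta,\mu$, with the following property. Suppose that on $[t_0,T]$, where $t_0\ge1$, the parameter $a$ is small and $\sup m_t+\sqrt t\,\norm k_{C^1}\le\e'$. If
\[
|S|\le K\ell^{-2}w_{\beta,\mu}\ \text{ everywhere},\qquad|k|\le Kw_{\beta,\mu}\ \text{ where }t=t_0\text{ or }\rho\le R,
\]
then $|k|\le CKw_{\beta,\mu}$ on $M\times[t_0,T]$. The smallness required of $a$ does not depend on $\beta,\mu$.
\end{lem}

\begin{proof}
Let $b=\beta+\frac\mu2<\frac n2$ and $\xi=r/\sqrt t$. For a function $F(\xi)$,
\[
(\d_t+\mathring\Delta)(t^{-b}F)=t^{-b-1}\mathcal MF,\qquad\mathcal MF=-F''-\Big(\frac{n-1}\xi+\frac\xi2\Big)F'-bF .
\]
Consider $F_1=e^{-\xi^2/4}$, $F_2=(1+\xi^2)^{-n/2}$ and $F_3=\xi^{-\mu}\theta(\xi)$. Then
\begin{gather*}
\mathcal MF_1=(\tfrac n2-b)F_1,\qquad\mathcal MF_2=\big(\tfrac n2-b+O((1+\xi)^{-2})\big)F_2,\\
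\mathcal MF_3=\big(\mu(n-2-\mu)\xi^{-2}-\beta\big)F_3\quad\text{for }\xi\le\tfrac12 .
\end{gather*}
Choosing first $\lambda_2>0$ and then $\lambda_3>0$ small, we find that $F=F_1+\lambda_2F_2+\lambda_3F_3$ satisfies $\mathcal MF\ge c(1+\xi^{-2})F$. The function $W=t^{-b}F$ is comparable to $w_{\beta,\mu}$ on the end, and
\[
(\d_t+\mathring\Delta)W\ge c\,\ell^{-2}W,\qquad\ell|\d W|+\ell^2|\d^2W|\le CW .
\]

Where $k\neq0$, write $\n k=\n|k|\otimes k/|k|+\mathcal T$, with $\mathcal T$ orthogonal to $k$. For $\mathcal H=\d_t-\tg^{ij}\n^2_{ij}$ we have $|k|\,\mathcal H|k|=\langle\mathcal Hk,k\rangle-\tg^{ij}\langle\mathcal T_i,\mathcal T_j\rangle$. The last term absorbs the part $H_1*\mathcal T$ of \eqref{eq:k}, so
\[
\mathcal H|k|\le C|H_1|\,\big|\n|k|\big|+C\big(|H_1|^2+|H_2|+|\Rm|\big)|k|+|S| .
\]
On $\{\rho\ge R\}$ we have $|\Rm|\le CR^{-n}\ell^{-2}$. Together with \eqref{eq:coeff}, this gives
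\[
\mathcal HW-C|H_1||\n W|-C\big(|H_1|^2+|H_2|+|\Rm|\big)W\ge\big(c-C\e'-CR^{-n}\big)\ell^{-2}W .
\]
For $\e'$ small and $R$ large, a fixed multiple of $KW$ is thus a supersolution which dominates $|k|$ on the parabolic boundary. Since $k$ and the coefficients are bounded, the maximum principle applies.
\end{proof}

\subsection{A Liouville theorem}

The next lemma is the only place where linear stability is used. For the Eguchi--Hanson metric, compare \cite{BK17}.

\begin{lem}\label{lem:liouville}
Let $v$ be a continuous weak solution of $\d_tv+\Delta_Lv=-b^i(t)e_i$ on $M\times(-\infty,0]$, with $b$ bounded. If $|v|\le C\rho^{-1/2}$ and $(v_t,\zeta_i)=0$ for all $t,i$, then $v=0$.
\end{lem}

\begin{proof}
Fix $s>0$. The tensor
\[
y_t=v_t-v_{t-s}+e_i\int_{t-s}^tb^i\,dt'
\]
solves $\d_ty+\Delta_Ly=0$, and $|y|\le C_s\rho^{-1/2}$. Interior estimates on parabolic cylinders of size $\rho$ give $|\n^jy|\le C\rho^{-1/2-j}$. So for large $l$, the solution $\d_t^ly=(-\Delta_L)^ly$ is bounded in $H^2$, uniformly in time. As $\Delta_L\ge0$, the spectral theorem gives
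\[
\norm{\d_t^{l+1}y_t}_{L^2}=\norm{\Delta_Le^{-(t-t')\Delta_L}\d_t^ly_{t'}}_{L^2}\le\frac C{t-t'}\qquad\text{for all }t'<t .
\]
Thus $y$ is a polynomial in $t$. Being bounded, it is constant, so $y\in\K$. Then $v_t-v_{t-s}$ lies in $\K$ and is orthogonal to all $\zeta_i$, so it vanishes. Hence $v$ is independent of $t$ and $\Delta_Lv=-b^ie_i$. Pairing with the $e_j$ gives $b=0$. So $v\in\K$, and therefore $v=0$.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
There are $\e,\delta_1>0$ with the following property. If $|a_0|\le\frac\e2$ and $\delta\le\delta_1$, the solution of \eqref{eq:flow} continues as long as $|a(t)|\le\e$. During this time, for all $j\ge0$,
\begin{gather}
|\dot a|\le C\omega,\qquad|\n^jk|\le C_j\,\omega\,\rho^{-1/2}(1+\rho/\sqrt t)^{1/2-n},\label{eq:main}\\
|\n^j\Ric_{\tg}|\le C_j\frac\delta t,\qquad|\n^jX|\le C_j\Big(\frac{m_t\,\ell}t+\omega\Big).\label{eq:RicX}
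\end{gather}
\end{prop}

\begin{proof}
Let $w=w_{3/2,1/2}$, which is allowed since $n\ge4$, and let $R$ be given by Lemma \ref{lem:barrier}. Assume, with $\e$ to be chosen, that
\begin{equation}\label{eq:boot}
\delta\le\e,\qquad|a(t)|\le\e,\qquad\sqrt t\,\norm{k_t}_{C^1}\le\e\qquad\text{for }t\in[1,T].
\end{equation}
Put
\[
\Omega=T^{3/2}\omega(T),\qquad\Lambda=\max_{1\le t\le T}t^{3/2}\norm{k_t}_{C^1(\{\rho\le R\})}.
\]
For $\rho\le\sqrt t$, Lemma \ref{lem:error} and \eqref{eq:omega} give $|E|\le C\Omega t^{-3/2}\rho^{-n}$, while $\ell^{-2}w\ge ct^{-3/2}\rho^{-5/2}$. For $\rho\ge\sqrt t$, we have $|E|\le C\delta t^{-1}\rho^{-n}$ and $\ell^{-2}w\ge ct^{-3/4}\rho^{-n}$. As $\delta\le\Omega$, it follows that
\begin{equation}\label{eq:Ew}
|E|\le C\Omega\,\ell^{-2}w,\qquad|\dot a|\le C\Lambda t^{-3/2},\qquad|S|\le C(\Omega+\Lambda)\ell^{-2}w .
\end{equation}
Also $|k_1|\le C\Omega w$. By Lemma \ref{lem:barrier},
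\begin{equation}\label{eq:kw}
|k|\le C(\Omega+\Lambda)\,w\qquad\text{on }M\times[1,T].
\end{equation}

We claim that $\Lambda\le C\Omega$ if $\e$ is small enough. Otherwise, there are solutions satisfying \eqref{eq:boot} with $\e_\nu\to0$ and $\Omega_\nu/\Lambda_\nu\to0$. Let $\Lambda_\nu$ be attained at time $t_\nu$. For $s\in[1-t_\nu,0]$ set
\[
v_\nu(s)=\frac{t_\nu^{3/2}}{\Lambda_\nu}\,k_\nu(t_\nu+s),\qquad b_\nu(s)=\frac{t_\nu^{3/2}}{\Lambda_\nu}\,\dot a_\nu(t_\nu+s).
\]
By \eqref{eq:Ew} and \eqref{eq:kw},
\[
\rho^{1/2}|v_\nu|+|b_\nu|\le C\Big(\frac{t_\nu}{t_\nu+s}\Big)^{3/2},
\]
and the rescaled term $E$ tends to zero locally uniformly. By \eqref{eq:coeff}, the operator in \eqref{eq:k} converges to $\d_t+\Delta_L$, and $\d_ih_{a_\nu}\to e_i$.

After passing to a subsequence, $t_\nu$ tends to infinity or converges. In the second case, the initial values $v_\nu(1-t_\nu)$ tend to zero in $C^2$. We then extend $v_\nu$ to earlier times by its initial value, and $b_\nu$ by zero. In both cases, parabolic $L^q$-estimates with $q>n+2$ give a subsequence along which $v_\nu$ and $\n v_\nu$ converge locally uniformly and $b_\nu$ converges weakly. The limit $v$ satisfies the assumptions of Lemma \ref{lem:liouville}. But $\norm{v(0)}_{C^1(\{\rho\le R\})}=1$, a contradiction. This proves the claim and fixes $\e$.

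Evaluating at $t=T$, we get \eqref{eq:main} for $j=0$ whenever \eqref{eq:boot} holds. Parabolic estimates on cylinders of unit size give the case $j=1$. Differentiating \eqref{eq:k} in space and using Lemma \ref{lem:error} gives all $j$. In particular, $\norm{k_t}_{C^1}\le C\delta/t$. If $\delta_1$ is small, this improves the last condition in \eqref{eq:boot}, which therefore holds as long as $|a|\le\e$. The derivative bounds allow us to continue the solution.

Finally, \eqref{eq:RicX} follows from \eqref{eq:gamma} and \eqref{eq:main}, because $\Ric_{h_a}=0$ and $V(h_a,\hh)=0$.
\end{proof}

\begin{lem}\label{lem:Lp}
For each $p\in(1,\infty)$ there is a $c_p>0$ such that, in the situation of Proposition \ref{prop:main}:
\begin{itemize}
\item[(i)] If $\delta\le c_p$, then $\norm{k_t}_{L^p}\le C_p\delta$.
\item[(ii)] If $|a(t)|\le\e$ for all $t$ and $\sup m_t\to0$, then $\norm{k_t}_{L^p}\to0$ as $t\to\infty$.
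\end{itemize}
\end{lem}

\begin{proof}
Choose $\mu$ with $\max\{0,\frac np-2\}<\mu<\min\{n-2,\frac np\}$. Then
\[
\norm{w_{1,\mu}}_{L^p}\le Ct^{-1-\frac\mu2+\frac n{2p}},
\]
and the exponent is negative. By Lemma \ref{lem:error} and \eqref{eq:main},
\[
|S|\le C\delta t^{-1}\rho^{-n}\le C\delta\,\ell^{-2}w_{1,\mu},\qquad\norm{k_t}_{C^1}\le C\delta/t,\qquad|k_{t_0}|\le C_{t_0}\delta\rho^{-n}.
\]
So Lemma \ref{lem:barrier} applies with $\beta=1$. We take $t_0=1$ in (i), and $t_0$ large in (ii).
\end{proof}

\section{Long-time existence and convergence}\label{sec:long}

\subsection{Convergence of the Ricci flow}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for (ii)]
Take $a_0=0$, $u_0=g_0-\hh$ and $U$ as in \eqref{eq:U}. By \eqref{eq:main} and \eqref{eq:omega},
\[
|a(1)|+\int_1^t|\dot a|\,dt'\le C\norm{u_0}_* .
\]
We choose $\delta_0$ so that this is at most $\frac\e4$. Then $\tg_t$ exists for all time, and $a(t)$ has a limit $a_\infty$. Put $h_\infty=h_{a_\infty}$. By \eqref{eq:gamma} and \eqref{eq:main}, $\tg_t\to h_\infty$ in $C^\infty_\loc$.

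The convolution of $\min\{1,|x|^2/t\}|x|^{-n}$ with $t^{-n/2}e^{-|x|/\sqrt t}$ is at most $C(t+|x|^2)^{-n/2}$. So \eqref{eq:gamma} gives $\norm{\gamma_t}_*\le C\norm U_*$. We also have $\norm{k_t}_*\le C\delta$ and $\norm{h_a-\hh}_*\le C|a|$. Together with Lemma \ref{lem:L1} for $t\le1$, this shows that $\norm{\tg_t-\hh}_*\le C\norm{u_0}_*$.

If $u_0\in L^p$, Young's inequality gives
\begin{equation}\label{eq:mp}
\norm{m_t}_{L^p}\le C\norm{u_0}_{L^p},\qquad\sup m_t\le Ct^{-\frac n{2p}}\norm{u_0}_{L^p}.
\end{equation}
Approximating $U$ by compactly supported functions and using $p>1$, we also get $\norm{m_t}_{L^p}\to0$. Since $|\gamma_t|\le Cm_t$, the assertions in (i) for $\tg_t$ follow from Lemma \ref{lem:Lp}, \eqref{eq:ha} and Lemma \ref{lem:L1}.

For $t<1$, put $X_t=V(\tg_t,\hh)$. Then $|X_t|\le C\delta_0t^{-1/2}$ for all $t>0$. So $-X_t$ generates diffeomorphisms $\varphi_t$ with $\varphi_0=\mathrm{id}$, and $g_t=\varphi_t^*\tg_t$ is the Ricci flow starting at $g_0$. We put $\phi_t=\varphi_t^{-1}$.

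It remains to show that $\varphi_t$ converges to a diffeomorphism. If $\delta_0$ is small, then $|\frac d{dt}\rho|\le\frac14t^{-1/2}$ along each trajectory. So a trajectory which has entered $\{\rho\le\sqrt t\}$ stays there, and before that time $\rho$ changes by at most a factor $2$. In this region, \eqref{eq:RicX} and \eqref{eq:omega} give $|\n^jX|\le C_j\omega\rho$. As $\omega$ is integrable, we conclude that
\[
C^{-1}\rho\le\rho\circ\varphi_t\le C\rho\qquad\text{for all }t .
\]
On each compact set, all $C^j$-norms of $X_t$ are integrable over $[1,\infty)$. Hence $\varphi_t$ and $\varphi_t^{-1}$ converge in $C^\infty_\loc$. The limit $\varphi_\infty$ is a diffeomorphism, and $g_t\to\varphi_\infty^*h_\infty$.
\end{proof}

\subsection{Convergence rates}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Let $\sigma=\frac n{2p}$. The proof restarts the construction finitely many times. Say that the flow is in the state $(a,I,P)$ at time $t$ if, for some diffeomorphism $\phi$, the tensor $\phi^*g_t-h_a$ has bounded derivatives and
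\[
\norm{\phi^*g_t-h_a}_{L^\infty}\le I,\qquad\norm{\phi^*g_t-h_a}_{L^p}\le P .
\]
Suppose that this holds with $|a|\le\frac\e2$. Let $\tau\ge2$, and assume that $I\log\tau$ is small, depending on $p$. Apply Proposition \ref{prop:main} with $a_0=a$ and the initial metric $\phi^*g_t$. Since $\omega(t')\le CI/t'$, it applies up to time $\tau$. By uniqueness \cite{CZ06}, it describes our flow on $[t,t+\tau]$. By \eqref{eq:main}, \eqref{eq:mp} and Lemma \ref{lem:Lp} (i), the flow at time $t+\tau$ is in a state $(a',I',P')$ with
\begin{equation}\label{eq:step}
|a'-a|\le CI\log\tau,\qquad I'=C(\tau^{-\sigma}P+\tau^{-1}I),\qquad P'=C(P+I).
\end{equation}
By \eqref{eq:RicX}, we also have $\norm{\Ric_{g_{t+\tau}}}_{C^j}\le C_jI/\tau$.

Now let $t$ be large, fix an integer $L\ge\sigma$, and put $\tau=\frac t{2(L+1)}$. By the previous subsection, the flow at time $\frac t2$ is in a state $(a,I_0,P_0)$ with
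\[
|a|\le\tfrac\e4,\qquad I_0\le C(t^{-\sigma}+t^{-1}),\qquad P_0=o(1).
\]
Iterating \eqref{eq:step}, we get for $1\le i\le L$
\[
P_i\le C(P_0+I_0),\qquad I_i\le C\tau^{-\sigma}(P_0+I_0)+C\tau^{-i}I_0 .
\]
In particular $I_i\log\tau\to0$, so each step is allowed, and $I_L=o(t^{-\sigma})$. One more step gives $\norm{\Ric_{g_t}}_{C^j(g_t)}=o(t^{-1-\sigma})$. Integrating $\d_tg=-2\Ric$ from $t$ to $\infty$ gives the second estimate, by induction on $j$.
\end{proof}

\subsection{Positive scalar curvature rigidity}

As in \cite{App18,KP20}, we compare the decay of the curvature with a lower bound for the heat kernel.

\begin{proof}[Proof of Theorem \ref{thm:psc}]
Let $g_t$ be the Ricci flow starting at $g$. It is complete and smooth up to $t=0$. Such flows preserve $\scal\ge0$, without any curvature assumption \cite[Corollary 2.3]{Che09}. Suppose that $g$ is not Ricci-flat. Since $(\d_t+\n^*\n)\scal=2|\Ric|^2$ along the flow, the strong maximum principle gives $\scal_{g_1}>0$.

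For a complete Ricci flow with bounded curvature, the heat kernel satisfies Perelman's bound $H(x,t;y,1)\ge(4\pi(t-1))^{-n/2}e^{-l}$, where
\[
l=\frac1{2\sqrt{t-1}}\inf_c\int_1^t\sqrt{t-t'}\,\big(\scal_{g_{t'}}+|\dot c|^2_{g_{t'}}\big)\,dt'
\]
and $c$ runs from $y$ to $x$, see \cite{Per02} and \cite[Section 6.5]{KP20}. By Theorem \ref{thm:main} (ii), $\sup|\Ric_{g_t}|$ is integrable on $[1,\infty)$, and the metrics $g_t$, $t\ge1$, are uniformly equivalent. Taking a $g_1$-geodesic for $c$, we get $l\le C$ if $t\ge2$ and $d_{g_1}(x,y)\le\sqrt t$. Hence
\begin{equation}\label{eq:lower}
\scal_{g_t}(x)\ge c\,t^{-n/2}\int_{B(x,\sqrt t)}\scal_{g_1}\,dV_{g_1}\ge c'\,t^{-n/2}
\end{equation}
for fixed $x$. But Theorem \ref{thm:main} (ii) with $p=\frac n{n-2}$ gives $\scal_{g_t}(x)=o(t^{-n/2})$, a contradiction.
\end{proof}

\begin{rem}\label{rem:rate}
Let $\frac np<\tau<n-2$, and let $v=\O(\rho^{-\tau})$ solve $\n^*\n v=\rho^{-2-\tau}$. For small $\eta>0$, the metric $g_0=(1+\eta v)^{4/(n-2)}\hh$ is close to $\hh$ in $L^p\cap L^\infty$, and $\scal_{g_0}\ge c\rho^{-2-\tau}$. As $g_0$ has bounded geometry, \eqref{eq:lower} holds with $g_0$ in place of $g_1$. This gives $\scal_{g_t}(x)\ge ct^{-1-\tau/2}$, and hence $\log(dV_{g_t}/dV_{g_\infty})(x)\ge ct^{-\tau/2}$. So neither exponent in Theorem \ref{thm:main} (ii) can be improved if $p>\frac n{n-2}$.
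\end{rem}

\section{Bounded perturbations}\label{sec:infty}

We show that a change of the cone angle at distance $r$ rescales the ALE metric at time $r^2$.

\subsection{The scaling direction}

We write $(\cdot,\cdot)_a$ for the $L^2$-product of $h_a$. In this subsection, derivatives refer to $h_a$. The deformation $\n^2\Theta-h$ used below is known from work of Biquard and Hein \cite{BH23}.

\begin{lem}\label{lem:scaling}
For small $a$, the $L^2$-kernel of $\Delta_{L,h_a}$ has a basis $e_i(a)$ which is $\O(\rho^{-n})$ uniformly in $a$, and smooth in $a$ with values in $C^{2,\alpha}_{-\tau}$ for $\tau<n-2$. The matrix $G_{ij}(a)=(e_i(a),\d_jh_a)_a$ is invertible and $C^1$. There is a $C^1$ vector field $\Xi$ near $0\in\R^N$, with flow $\Psi_s$, such that $h_{\Psi_s(0)}$ is isometric to $e^{-s}\hh$, and
\begin{equation}\label{eq:flux}
\int_{\{r=r_0\}}e_i(a)(\d_r,\d_r)\,dA=r_0^{-1}(G\Xi)_i(a)+O(r_0^{-2}).
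\end{equation}
\end{lem}

\begin{proof}
For $1<\tau<n-2$, solve $\n^*\n Y_i=(\div-\frac12d\,\tr)(\d_ih_a)$ with $Y_i\in C^{3,\alpha}_{1-\tau}$, and put
\[
e_i(a)=\d_ih_a+\L_{Y_i}h_a .
\]
This tensor is annihilated by $\Ric'_{h_a}$ and by $\div-\frac12d\,\tr$, hence by $\Delta_{L,h_a}$. By Lemma \ref{lem:decay}, it is $\O(\rho^{-n})$. Since $e_i(0)=e_i$, the $e_i(a)$ are independent. They span the kernel, whose dimension is upper semicontinuous. By \eqref{eq:orth}, $G_{ij}=(e_i(a),e_j(a))_a$. By interpolation with the $\O(\rho^{-n})$ bounds, $h_a-\hh$ is $C^1$ and $e_i(a)$ is continuous in $a$ with values in $C^{2,\alpha}_{-\tau}$ for every $\tau<n$. So $G$ is $C^1$.

Solve $\tr\n^2\Theta=n$ with $\Theta-\frac12\rho^2=\O(\rho^{-1})$. The Hessian intertwines the Laplacian with $\Delta_{L,h_a}$, so $\n^2\Theta-h_a$ is a decaying element of the kernel. Define $\Xi(a)$ by
\[
\n^2\Theta-h_a=\Xi^ie_i(a).
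\]
Then $\Xi$ is $C^1$. We have $\Xi^i\d_ih_a=-h_a+\L_Yh_a$, where $Y=\frac12\n\Theta-\Xi^iY_i$ grows linearly and is therefore complete. This shows that $h_{\Psi_s(0)}$ is isometric to $e^{-s}\hh$. Finally, $e_i(a)$ is trace-free and divergence-free, so
\[
\int_{\{r=r_0\}}e_i(a)(\n\Theta,\nu)\,dA=\int_{\{\rho\le r_0\}}\langle e_i(a),\n^2\Theta-h_a\rangle\,dV=(G\Xi)_i+O(r_0^{-n}),
\]
where $\nu$ is the outer normal. Since $\n\Theta=r\d_r+O(r^{-2})$, this gives \eqref{eq:flux}.
\end{proof}

\subsection{Radial perturbations}

\begin{prop}\label{prop:radial}
Fix constants $A'_j$. There are $s_0,C>0$ such that the following holds for small $\delta$. Let $\bar f\colon[1,\infty)\to(0,\delta]$ be nonincreasing, with $r^{1/2}\bar f$ nondecreasing and $\int_1^\infty\bar f^2\frac{dr}r\le\delta$. Let $f$ be a smooth function which vanishes for $r\le2R_0$ and satisfies
\[
|(r\d_r)^jf|\le A'_j\bar f,\qquad|F(r)|\le s_0,\quad\text{where }F(r)=\int_0^rf(r')\frac{dr'}{r'} .
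\]
Then the Ricci flow which starts at time $1$ from $\hh+f\,dr^2$ exists for all time, and
\[
d_L\big(g_t,\,e^{-F(\sqrt t)}\hh\big)\le C\delta .
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:main} with $a_0=0$, $u_1=f\,dr^2$ and $U=\bar f(\rho)$. Then $a(1)=0$ and $k_1=0$. We work on the time interval on which $|a|\le\e$, and write $\bar m=\bar f(\sqrt t)$ and $\xi=\rho/\sqrt t$.

\emph{Step 1: The flow on the cone.} The monotonicity assumptions give $m_t(x)\le C\bar f(\sqrt{t+|x|^2})$ and $\omega\le C\bar m/t$. For $|x|\ge\sqrt t$, we apply \eqref{eq:local} at scale $|x|$ and obtain $|\d^jv_t|\le C_j\bar m|x|^{-j}$. In this region $\psi_t=\mathrm{id}$. Combining this with \eqref{eq:gamma} and \eqref{eq:main}, we get for $j\le2$
\begin{gather}
|\n^j\gamma|\le C\bar m\rho^{-j}\min\{1,\xi\}^2,\qquad|\d_t\gamma|\le C\bar m\,t^{-1}\min\{\xi,\xi^{-1}\}^2,\label{eq:sym}\\
|\n^jX|\le C\bar m\rho^{-1-j}\min\{1,\xi\}^2+C\omega\rho^{-1/2}.\notag
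\end{gather}
The bounds in \eqref{eq:sym} also hold for $\bar\gamma$, with $|x|$ in place of $\rho$. The flow on $\R^n$ is $\mathrm O(n)$-invariant, so $\bar\gamma=q_1(r,t)\he+q(r,t)\,dr^2$. Define
\[
\kappa(t)=-\int_0^\infty\d_tq\,\frac{dr}r,\qquad K(t)=\int_1^t\kappa\,dt'=\int_0^\infty\big(f(r)-q(r,t)\big)\frac{dr}r .
\]
Then $|\kappa|\le C\bar m/t$. We have $|q|\le C\delta r^2/t$ for $r\le\sqrt t$, and $|q-f|\le C\delta t/r^2$ for $r\ge\sqrt t$. Hence
\begin{equation}\label{eq:K}
K(t)=F(\sqrt t)+O(\delta).
\end{equation}

\emph{Step 2: The equation for $a$.} With $y=\gamma+k$, equation \eqref{eq:flow} reads
\[
\dot a^j\d_jh_a+\d_t\gamma+\d_tk=-2\Ric'_{h_a}(y)+\L_Xh_a+Q,
\]
where, with derivatives taken with respect to $h_a$,
\[
|Q|\le C\big(|y||\n^2y|+|\n y|^2+\rho^{-n-2}|y|^2+|X||\n y|+|\n X||y|\big).
\]
We pair this with $e_i(a)$. The two linear terms on the right drop out by \eqref{eq:orth}. By Step 1 and \eqref{eq:main},
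\[
|Q|\le C\bar m^2\rho^{-2}\min\{1,\xi\}^4+C\bar m\,\omega\rho^{-1/2},
\]
so $|(Q,e_i(a))_a|\le C\bar m^2/t$. Since $e_i(a)$ is trace-free and $h_a-\he=\O(r^{-n})$, the estimates \eqref{eq:flux} and \eqref{eq:sym} give
\[
(\d_t\gamma,e_i(a))_a=-\kappa\,(G\Xi)_i+O(\delta t^{-3/2}).
\]
The $a$-derivatives of $e_i(a)$ are $O(\rho^{9/4-n})$, and $\int|k|\rho^{9/4-n}dV\le Ct\omega$ by \eqref{eq:main}. Therefore
\[
(\d_tk,e_i(a))_a=\frac d{dt}(k,e_i(a))_a+O(t\omega^2).
\]
Let $z\in\R^N$ be defined by $G_{ij}z^j=(k,e_i(a))_a$. Then $|z|\le C\omega$, and the above estimates combine to
\begin{equation}\label{eq:ode}
\frac d{dt}(a+z)=\kappa\,\Xi(a+z)+O\big(\bar m^2t^{-1}+\delta t^{-3/2}\big).
\end{equation}

\emph{Step 3: Conclusion.} We may assume that $\e$ is so small that Lemma \ref{lem:scaling} holds for $|a|\le3\e$. Choose $s_0$ so that $\Psi_s$ moves points of $\{|a|\le2\e\}$ by at most $\frac\e2$ for $|s|\le2s_0$. By \eqref{eq:ode}, the derivative of $\Psi_{-K(t)}(a+z)$ is $O(\bar m^2t^{-1}+\delta t^{-3/2})$. Its integral over $[1,\infty)$ is $O(\delta)$. With \eqref{eq:K}, this gives
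\[
a(t)=\Psi_{F(\sqrt t)}(0)+O(\delta).
\]
For small $\delta$, it follows that $|a(t)|$ never reaches $\e$, so the flow exists for all time. Since $\norm{\tg_t-h_{a(t)}}_{L^\infty}\le C\delta$, the estimate for $d_L$ follows from Lemma \ref{lem:scaling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infty}]
We first show that $d_L(e^{-s}\hh,\hh)>0$ for $s\ne0$. Otherwise there are diffeomorphisms $\phi_\nu\colon(M,\hh)\to(M,e^{-s}\hh)$ whose bi-Lipschitz constants tend to $1$. Fix $o\in M$. If $\phi_\nu(o)$ is unbounded, then $(M,\hh)$ is a pointed limit of larger and larger almost Euclidean balls, and so it is flat. If it is bounded, a subsequence converges to an isometry. This is impossible since $0<\sup|\Rm|<\infty$.

Let $s=s_0/2$ and $\e_0=\frac12d_L(e^{-s}\hh,\hh)$. In the examples below, the constants $A_j'$ do not depend on $s$ or $\delta$ as long as $\delta\le s$. The shift of the initial time from $1$ to $0$ is irrelevant.

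For (i), put $L=\log(e^2+r)$ and
\[
\bar f=\frac\delta L,\qquad f=\chi(r/2)\,\frac\delta L\cos\Big(\frac\delta s\log L\Big).
\]
Then $F=s\sin(\frac\delta s\log L)+O(\delta)$, and Proposition \ref{prop:radial} applies. Along one sequence of times tending to infinity, $g_t$ is $C\delta$-close to $\hh$. Along another, it is $C\delta$-close to $e^{-s}\hh$.

For the first part of (ii), apply Proposition \ref{prop:main} with $U$ as in \eqref{eq:U}. Since $\omega\le C\delta/t$, we get $|a(t)|\le C\delta\log(2+t)$, which stays below $\e$ up to time $e^{c/\delta}$. Moreover, $|\gamma|+|k|\le C\delta$. For the second part, put $r_\delta=e^{s/\delta}$ and
\[
\bar f=\delta\min\{1,(r_\delta/r)^{1/2}\},\qquad f=\delta\,\chi(r/2)\,\theta(r/r_\delta).
\]
Then $\int_1^\infty\bar f^2\frac{dr}r=\delta s+\delta^2\le\delta$ and $F=\delta\log\min\{r,r_\delta\}+O(\delta)$ for $r\ge1$. By Proposition \ref{prop:radial}, $g_t$ is $C\delta$-close to $e^{-s}\hh$ for all $t\ge r_\delta^2$.
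\end{proof}

\end{document}
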